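\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\DeclareMathOperator{\sech}{sech}

\title{Minimal surfaces of small area in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a closed minimal surface spanning $\mathbb{S}^n$, $n\geq 3$, has area greater than $\frac{2\pi}{3}(n+4)$. In particular, whatever its topology and codimension, a minimal surface with no more area than the Veronese lies in a totally geodesic $\mathbb{S}^4$, and one with area at most $16\pi/3$ is a totally geodesic sphere. The proof rests on an exact formula which writes $|\Sigma|-4\pi$ as a sum of non-negative spectral terms.
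\end{abstract}
\maketitle

\section{Introduction}
This paper is about closed minimal surfaces of small area in the round sphere $\mathbb{S}^n$, with $n$ arbitrary. By the monotonicity formula the least area is $4\pi$, and only the totally geodesic spheres attain it. The next value is expected to be $6\pi$, the area of the Veronese projective plane $\Sigma_{\mathbb{RP}}\subset\mathbb{S}^4$. This expectation is closely tied to Kusner's conjecture \cite{Kusner} that $\Sigma_{\mathbb{RP}}$ has the least Willmore energy of all closed surfaces other than spheres.

The sharp results that hold in every genus need the codimension to be small. In $\mathbb{S}^3$, Marques-Neves \cite{MN} showed the next area is $2\pi^2$. In $\mathbb{S}^4$, Bernstein-Ketover \cite{BK1} showed that no orientable minimal surface has Morse index five, and Carlotto-Li-Wang \cite{CLW} showed that $\Sigma_{\mathbb{RP}}$ is the only embedded one that does. Together with the filling argument of \cite{BK2}, this gives the bound $6\pi$ for surfaces in $\mathbb{S}^4$ of non-zero normal Euler number. Both index theorems rely on the normal bundle having rank two.

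We show that in the relevant range of areas the codimension is automatically at most two. Say that $\Sigma\subset \mathbb{S}^n$ \emph{spans} $\mathbb{S}^n$ if it lies in no totally geodesic $\mathbb{S}^{n-1}$, and write $|\Sigma|$ for its area, counted with multiplicity. The main result is:
\begin{thm}\label{MainThm}
For $n\geq 3$, let $\Sigma$ be a closed connected minimal surface, possibly immersed and possibly non-orientable, that spans $\mathbb{S}^n$. Then
$$
|\Sigma|>\frac{2\pi}{3}(n+4).
$$
\end{thm}
\begin{rem}
For $n=2$ the two sides are equal. For $n\geq 4$ we prove more: $|\Sigma|>\frac{2\pi}{3}(m+3)$ whenever $2$ is an eigenvalue of $-\Delta_\Sigma$ of multiplicity $m\geq 5$.
\end{rem}
When $n=5$ the right hand side is exactly the area of the Veronese. This leads to:
\begin{cor}\label{AreaCor}
For $n\geq 4$, let $\Sigma\subset\mathbb{S}^n$ be a closed connected minimal surface, possibly immersed, with $|\Sigma|\leq 6\pi$. Then $\Sigma$ is embedded in a totally geodesic $\mathbb{S}^4$ and falls in one of three cases:
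\begin{enumerate}
\item $\Sigma$ is a totally geodesic sphere;
\item $\Sigma$ is congruent to $\Sigma_{\mathbb{RP}}$;
\item $\Sigma$ spans this $\mathbb{S}^4$, has normal Euler number zero, and $|\Sigma|>16\pi/3$.
\end{enumerate}
If the Morse index of $\Sigma$ in $\mathbb{S}^n$ is at most $n+1$, then Case (1) or Case (2) holds.
\end{cor}
In the same way, a minimal surface of area at most $2\pi^2$ lies in $\mathbb{S}^5$, and one of area at most $8\pi$ lies in $\mathbb{S}^7$. We also obtain an explicit constant in Allard's theorem \cite{Allard} which does not depend on the codimension.
\begin{cor}\label{AllardCor}
Let $V$ be a three-dimensional stationary integral varifold in an open subset of $\Real^N$. Near any point of its support where the density is at most $4/3$, $V$ is a smooth submanifold of multiplicity one.
\end{cor}
The cone over $\Sigma_{\mathbb{RP}}$ shows that this fails at density $3/2$.

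Lower bounds on volume in terms of codimension go back to Cheng-Li-Yau \cite{CLY}, who compared the heat kernel of a minimal submanifold with that of the round sphere. For a surface spanning $\mathbb{S}^n$ their comparison gives
$$
1+(n+1)e^{-2t}\leq \frac{|\Sigma|}{4\pi}\sum_{l\geq 0}(2l+1)e^{-l(l+1)t}.
$$
With the best choice of $t$ this yields about $4.92\pi$ for $n=4$ and $5.49\pi$ for $n=5$, so it does not reach the area of the Veronese. Further volume gaps were found by Ding-Ge-Li \cite{DGL} and Ge-Li \cite{GL}. Closest to this paper is the work of Wang-Xie \cite{WX}, who obtain area gaps by combining the heat trace comparison with the monotonicity of Riesz means. They show, for instance, that a minimal torus spanning $\mathbb{S}^n$, $n\geq 5$, has area greater than $2\pi^2$. The Willmore conjecture for tori has since been proved in all codimensions by Ni-Wang \cite{NW}, so no torus occurs in Case (3).

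The proof of Theorem \ref{MainThm} starts from the commutator sum rules of Harrell-Stubbe \cite{HS1}, which underlie the universal eigenvalue inequalities for submanifolds \cite{CY, EHI}. The idea of playing these rules against Weyl's law is also known \cite{HS2}. What is new here is the weight against which they are summed. It is chosen so that every term vanishes on the round sphere and no term is ever negative, and the outcome is an identity for the area, Proposition \ref{FormulaProp}. The theorem follows by estimating the terms that involve the eigenvalue $2$.

We do not rule out Case (3) of Corollary \ref{AreaCor}. Thus the question of whether $\Sigma_{\mathbb{RP}}$ has the second smallest area is reduced to $\mathbb{S}^4$, but is not settled. It would be settled by the inequality $|\Sigma|\geq \pi(n+2)$ for surfaces spanning $\mathbb{S}^n$, which is an equality for both $\mathbb{S}^2$ and $\Sigma_{\mathbb{RP}}$. We do not know if this inequality holds; Remark \ref{VeroneseRem} explains what our estimate loses.

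\section{Background}
Throughout, $\Sigma$ is a closed connected surface and $\mathbf{x}:\Sigma\to\mathbb{S}^n\subset\Real^{n+1}$ is a minimal immersion, so $-\Delta_\Sigma\mathbf{x}=2\mathbf{x}$.

\subsection{Sum rules}
Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $-\Delta_\Sigma$ and let $\phi_0,\phi_1,\ldots$ be a corresponding orthonormal basis of real eigenfunctions. If $N(z)$ counts the $\lambda_j\leq z$, then Weyl's law says
\begin{equation}\label{Weyl}
\lim_{z\to\infty}\frac{N(z)}{z}=\frac{|\Sigma|}{4\pi}.
\end{equation}
Define
$$
w_{jk}=w_{kj}=\left|\int_\Sigma \phi_j\phi_k\,\mathbf{x}\right|^2\geq 0.
$$
As $\phi_0$ is constant, $w_{j0}=0$ unless $\lambda_j=2$. The identities in the next lemma are the sum rules of \cite{HS1, EHI}.
\begin{lem}\label{SumLem}
For every $j\geq 0$,
\begin{equation}\label{SumRules}
\sum_k w_{jk}=1,\quad \sum_k w_{jk}(\lambda_k-\lambda_j)=2,\quad \sum_k w_{jk}(\lambda_k-\lambda_j)^2=4+4\lambda_j.
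\end{equation}
Moreover, there is a constant $C$, depending on $\Sigma$, so that
\begin{equation}\label{FourthMoment}
\sum_k w_{jk}(\lambda_k-\lambda_j)^4\leq C(1+\lambda_j)^2.
\end{equation}
\end{lem}
\begin{proof}
Regard $\nabla\phi_j$ as a vector in $\Real^{n+1}$; it is orthogonal to $\mathbf{x}$. Then
$$
(-\Delta_\Sigma-\lambda_j)(\phi_j\mathbf{x})=2\phi_j\mathbf{x}-2\nabla\phi_j.
$$
By Parseval's identity, the three sums in \eqref{SumRules} are the $L^2$ inner products of $\phi_j\mathbf{x}$ with itself, of $\phi_j\mathbf{x}$ with this vector, and of this vector with itself. The sum in \eqref{FourthMoment} is the squared norm of
$$
(-\Delta_\Sigma-\lambda_j)^2(\phi_j\mathbf{x})=[\Delta_\Sigma,[\Delta_\Sigma,\mathbf{x}]]\phi_j.
$$
The double commutator is a differential operator of order two, and elliptic estimates give $\|\phi_j\|_{W^{2,2}}\leq C(1+\lambda_j)$.
\end{proof}
Thus each row $(w_{jk})_{k\geq 0}$ is a probability distribution for which $\lambda_k$ has mean $\lambda_j+2$ and variance $4\lambda_j$.

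\subsection{The weight}
Write $\lambda>0$ as $\lambda=s(s-1)$ with $s>1$, and set
$$
\lambda^+=s(s+1),\qquad \lambda^-=(s-1)(s-2).
$$
If $\lambda$ is an eigenvalue of the round $\mathbb{S}^2$, then $\lambda^\pm$ are the neighboring ones. Let
$$
D(\lambda,\mu)=(\mu-\lambda)^2-2(\lambda+\mu)=(\mu-\lambda^+)(\mu-\lambda^-).
$$
By \eqref{SumRules},
\begin{equation}\label{ZeroMean}
\sum_k w_{jk}D(\lambda_j,\lambda_k)=0\quad\text{and}\quad \sum_k w_{jk}(\lambda_k-\lambda_j-2)=0.
\end{equation}
Next, define
$$
\sigma(\lambda)=\sum_{i=0}^\infty\frac{(-1)^i}{(s+i)^2},\qquad \alpha(\lambda)=\frac{1}{2\lambda}-\sigma(\lambda).
$$
Since $\sigma(\lambda)+\sigma(\lambda^+)=s^{-2}$, we have
\begin{equation}\label{FunctionalEq}
\alpha(\lambda)+\alpha(\lambda^+)=\frac{1}{s^2-1}-\frac{1}{s^2}=\frac{1}{\lambda\lambda^+}.
\end{equation}
The weight we use is the symmetric function
$$
E(\lambda,\mu)=D(\lambda,\mu)\left(\alpha(\lambda)+\alpha(\mu)-\frac{1}{\lambda\mu}\right),\qquad \lambda,\mu>0.
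$$
By \eqref{FunctionalEq}, both of its factors vanish at $\mu=\lambda^+$. To see that they always have the same sign we need an integral formula for $\sigma$.
\begin{lem}\label{StieltjesLem}
There is a positive measure $\omega$ on $(0,\infty)$ with
$$
\sigma(\lambda)=\int\frac{d\omega(b)}{\lambda+b}\quad\text{and}\quad\int d\omega(b)=\int b\,d\omega(b)=\frac12.
$$
In particular, $0<\alpha(\lambda)\leq\frac{1}{2\lambda^2}$.
\end{lem}
\begin{proof}
Let $\kappa=s-\frac12$, so $\kappa^2=\lambda+\frac14$. Recall that $\int_0^\infty\cos(t\xi)\sech(\pi\xi)\,d\xi=\frac12\sech(t/2)$. Integrating this against $e^{-\kappa t}dt$ on $(0,\infty)$ gives
$$
\int_0^\infty\frac{\kappa}{\kappa^2+\xi^2}\sech(\pi\xi)\,d\xi=\sum_{i=0}^\infty\frac{(-1)^i}{s+i}.
$$
Apply $-\partial_\kappa$, use $-\partial_\kappa\frac{\kappa}{\kappa^2+\xi^2}=\partial_\xi\frac{\xi}{\kappa^2+\xi^2}$, and integrate by parts to obtain
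$$
\sigma(\lambda)=\int_0^\infty\frac{-\xi\,\partial_\xi\sech(\pi\xi)}{\lambda+\frac14+\xi^2}\,d\xi.
$$
Take $\omega$ to be the image of the positive measure $-\xi\,\partial_\xi\sech(\pi\xi)\,d\xi$ under $b=\frac14+\xi^2$. Its mass is $\int_0^\infty\sech(\pi\xi)\,d\xi=\frac12$, and so
$$
\alpha(\lambda)=\int\frac{b}{\lambda(\lambda+b)}\,d\omega(b).
$$
Hence $\lambda^2\alpha(\lambda)$ increases to $\int b\,d\omega$ as $\lambda\to\infty$. By \eqref{FunctionalEq} this limit is $\frac12$.
\end{proof}

\begin{lem}\label{PositiveLem}
For all $\lambda,\mu>0$,
\begin{equation}\label{Factor}
E(\lambda,\mu)=\frac{(\mu-\lambda^+)^2(\mu-\lambda^-)}{\mu\lambda^+}\left(\frac1\lambda-\frac12+\int\frac{\mu\lambda^+\,d\omega(b)}{(\mu+b)(\lambda^++b)}\right)
\end{equation}
and $E(\lambda,\mu)\geq 0$.
\end{lem}
\begin{proof}
By \eqref{FunctionalEq} and the definition of $\alpha$,
$$
\alpha(\lambda)+\alpha(\mu)-\frac{1}{\lambda\mu}=\frac{\mu-\lambda^+}{\mu\lambda^+}\left(\frac1\lambda-\frac12\right)+\sigma(\lambda^+)-\sigma(\mu).
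$$
Lemma \ref{StieltjesLem} now gives \eqref{Factor}. To check the sign we may assume, by symmetry, that $\mu\geq\lambda$. Then $\mu>\lambda^-$. The integrand in \eqref{Factor} is at least $1-b/\mu-b/\lambda^+$, so the expression in parentheses is at least
$$
\frac1\lambda-\frac{1}{2\mu}-\frac{1}{2\lambda^+}>0.\qedhere
$$
\end{proof}

\subsection{Results in low codimension}
For the case $n=3$ of Theorem \ref{MainThm}, and for the corollaries, we use the following known facts about closed connected minimal surfaces.
\begin{enumerate}
\item[(a)] If $\Sigma\subset\mathbb{S}^n$ is not embedded, then $|\Sigma|\geq 8\pi$ \cite{LY}.
\item[(b)] If $\Sigma\subset\mathbb{S}^3$ is not totally geodesic, then $|\Sigma|\geq2\pi^2$. This combines (a), Almgren's theorem on minimal spheres \cite{Almgren} and \cite{MN}.
\item[(c)] If $\Sigma\subset\mathbb{S}^4$ is embedded, is not totally geodesic and has Morse index at most five, then it is congruent to $\Sigma_{\mathbb{RP}}$ \cite{CLW}.
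\item[(d)] If $\Sigma\subset\mathbb{S}^4$ has non-zero normal Euler number, then $|\Sigma|\geq6\pi$, and equality holds only if $\Sigma$ is the image of $\Sigma_{\mathbb{RP}}$ under a conformal transformation of $\mathbb{S}^4$ \cite{BK2, CLW}.
\end{enumerate}

\section{A formula for the area}
\begin{prop}\label{FormulaProp}
If $\Sigma\subset\mathbb{S}^n$ is a closed connected minimal surface, possibly immersed, then
\begin{equation}\label{Formula}
\frac{|\Sigma|}{\pi}=4+\sum_{j,k\geq1}w_{jk}\,E(\lambda_j,\lambda_k),
\end{equation}
and every term of the sum is non-negative.
\end{prop}
\begin{proof}
The last claim is Lemma \ref{PositiveLem}. For $\lambda>0$ and $\mu\geq0$ let
$$
F(\lambda,\mu)=\alpha(\lambda)D(\lambda,\mu)-\frac{\mu-\lambda-2}{\lambda}.
$$
By \eqref{ZeroMean}, $\sum_k w_{jk}F(\lambda_j,\lambda_k)=0$ for each $j\geq 1$. One checks that $F(2,0)=2$ and that $F(\lambda,\mu)+F(\mu,\lambda)=E(\lambda,\mu)$ when $\lambda,\mu>0$.

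Fix $z>2$ and add these identities over all $j$ with $0<\lambda_j\leq z$. The terms with $k=0$ contribute $F(2,0)\sum_j w_{j0}=2$. Symmetrizing the terms with $0<\lambda_k\leq z$ gives
\begin{equation}\label{Truncated}
2+\frac12\sum_{0<\lambda_j,\lambda_k\leq z}w_{jk}E(\lambda_j,\lambda_k)=-\sum_{0<\lambda_j\leq z<\lambda_k}w_{jk}F(\lambda_j,\lambda_k).
\end{equation}
It remains to show that the right hand side tends to $\frac{|\Sigma|}{2\pi}$ as $z\to\infty$.

Add the second identity of \eqref{SumRules} over all $j$ with $\lambda_j\leq z$. The terms with $\lambda_k\leq z$ cancel in pairs, and $w_{0k}=0$ when $\lambda_k>z$. Hence, by \eqref{Weyl},
$$
\sum_{0<\lambda_j\leq z<\lambda_k}w_{jk}\,\frac{\lambda_k-\lambda_j}{z}=\frac{2N(z)}{z}\longrightarrow\frac{|\Sigma|}{2\pi}.
$$
We compare this sum with the one in \eqref{Truncated}. Let $\lambda_1\leq\lambda\leq z<\mu$ and put $d=\mu-\lambda$. Then
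$$
F(\lambda,\mu)+\frac dz=\alpha(\lambda)(d^2-2d-4\lambda)+\frac2\lambda-\frac{d(z-\lambda)}{\lambda z}.
$$
As $0\leq z-\lambda\leq d$ and $0<\alpha(\lambda)\leq\frac{1}{2\lambda^2}$, it follows that
$$
\left|F(\lambda,\mu)+\frac dz\right|\leq C\left(\frac{d^2}{\lambda^2}+\frac1\lambda\right).
$$
Here and below $C$ depends only on $\Sigma$. So it suffices to show that $\sum_{0<\lambda_j\leq z}e_j(z)\to0$, where
$$
e_j(z)=\sum_{\lambda_k>z}w_{jk}\left(\frac{(\lambda_k-\lambda_j)^2}{\lambda_j^2}+\frac{1}{\lambda_j}\right).
$$

Fix $\epsilon\in(0,\frac12)$. If $(1-\epsilon)z<\lambda_j\leq z$, then $e_j(z)\leq C/z$ by \eqref{SumRules}. By \eqref{Weyl} there are at most $C\epsilon z$ such indices once $z$ is large, so together they contribute at most $C\epsilon$. If $\lambda_j\leq(1-\epsilon)z$, then $\lambda_k-\lambda_j\geq\epsilon z$ in every term of $e_j(z)$. By \eqref{FourthMoment},
$$
e_j(z)\leq\left(\frac{1}{\epsilon^2z^2}+\frac{1}{\epsilon^4z^3}\right)\sum_k w_{jk}\frac{(\lambda_k-\lambda_j)^4}{\lambda_j^2}\leq\frac{C}{\epsilon^4z^2}.
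$$
There are at most $Cz$ of these indices, so their contribution tends to zero. As $\epsilon$ was arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}
The sum rules determine the average of any quadratic polynomial in $\lambda_k$ over a row of $(w_{jk})$. So we bound $E$ from below by quadratics. For the rows with $\lambda_j=2$ we use
$$
q(\mu)=\frac18(\mu-6)^2-\frac{4}{75}\left(\mu-\frac{20}{3}\right)^2.
$$
This polynomial is too large when $\mu$ is near zero. However, a small eigenvalue makes its own contribution to \eqref{Formula}, and this will cover the error. Accordingly, for $\lambda=s(s-1)\in(0,\frac34)$, that is for $s\in(1,\frac32)$, we set
$$
\theta=\frac{2-s}{s},\qquad p_\lambda(\mu)=\frac{\theta^2}{\lambda}(\mu-\lambda^+)^2,\qquad r(\lambda)=\theta^2(8-3s-s^2)>0.
$$
\begin{lem}\label{QuadraticLem}
The polynomial $q$ satisfies:
\begin{enumerate}
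\item $q(2)\leq E(2,2)$;
\item $q(\mu)\leq2E(2,\mu)$ for $\mu\geq\frac34$;
\item $q(\mu)\leq2E(2,\mu)+r(\mu)$ for $0<\mu<\frac34$.
\end{enumerate}
\end{lem}
\begin{proof}
Let
$$
A=\sigma(6)=\frac{\pi^2}{12}-\frac34=0.072467\ldots.
$$
As $\sigma(2)+\sigma(6)=\frac14$, we have $\alpha(2)=A$. Thus $E(2,2)=2-16A>0.84$, while $q(2)=\frac{566}{675}<0.84$. This proves (1).

When $\lambda=2$ we have $\lambda^+=6$ and $\lambda^-=0$, so \eqref{Factor} reads
$$
E(2,\mu)=(\mu-6)^2\int\frac{\mu}{\mu+b}\,\frac{d\omega(b)}{6+b}.
$$
By Lemma \ref{StieltjesLem}, $\frac{d\omega(b)}{A(6+b)}$ is a probability measure with mean $\frac{1}{2A}-6=0.8996\ldots<0.9$. The function $b\mapsto\frac{\mu}{\mu+b}$ is convex and decreasing, and $2A>0.144$. So Jensen's inequality gives
\begin{equation}\label{Jensen}
2E(2,\mu)\geq\frac{0.144\,\mu}{\mu+0.9}\,(\mu-6)^2.
\end{equation}
If $\mu\geq6$, then the fraction in \eqref{Jensen} exceeds $\frac18$, and (2) follows.

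If $0<\mu<6$, then $\frac{20}{3}-\mu\geq\frac{10}{9}(6-\mu)$, and so
$$
q(\mu)\leq\left(\frac18-\frac{4}{75}\cdot\frac{100}{81}\right)(6-\mu)^2\leq0.06\,(6-\mu)^2.
$$
Together with \eqref{Jensen} this gives
\begin{equation}\label{Deficit}
q(\mu)-2E(2,\mu)\leq(6-\mu)^2\,\frac{0.054-0.084\,\mu}{\mu+0.9}.
\end{equation}
The right hand side is non-positive for $\mu\geq\frac{9}{14}$. This finishes (2), and proves (3) in that range.

Finally, suppose $\mu=s(s-1)<\frac{9}{14}$ and let $t=s-1\in(0,\frac12)$. We have $\mu+0.9\geq0.72s^2$, because $0.28s^2-s+0.9$ has negative discriminant. As $(6-\mu)^2\leq 36$, the right hand side of \eqref{Deficit} is at most $s^{-2}(2.7-4.2\mu)$. On the other hand,
\begin{align*}
s^2r(\mu)-(2.7-4.2\mu)&=(1-t)^2(4-5t-t^2)-2.7+4.2\,t(1+t)\\
&=1.3-8.8\,t+17.2\,t^2-3t^3-t^4\\
&\geq1.3-8.8\,t+15.45\,t^2.
\end{align*}
This is positive since $8.8^2=77.44<80.34=4\cdot1.3\cdot15.45$, and (3) follows.
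\end{proof}

\begin{lem}\label{SmallLem}
If $0<\lambda<\frac34$ and $\mu>0$, then
\begin{equation}\label{SmallBound}
p_\lambda(\mu)\leq\frac{2\mu}{\lambda+\mu}\,E(\lambda,\mu).
\end{equation}
Moreover, if $\lambda_j=\lambda$, then
\begin{equation}\label{SmallMean}
\sum_{k\geq1}w_{jk}\,p_\lambda(\lambda_k)=p_\lambda(2)+r(\lambda).
\end{equation}
\end{lem}
\begin{proof}
Observe that $0<\theta<1$, $\lambda^-=-\theta\lambda$ and $2-\lambda=\theta\lambda^+$. Dropping the integral in \eqref{Factor} gives
$$
E(\lambda,\mu)\geq(\mu-\lambda^+)^2\,\frac{\mu+\theta\lambda}{\mu}\cdot\frac{\theta}{2\lambda}\geq\frac{\lambda+\mu}{2\mu}\,p_\lambda(\mu),
$$
which is \eqref{SmallBound}. As $\lambda\neq 2$, we have $w_{j0}=0$. So, by \eqref{SumRules},
$$
\sum_{k\geq1}w_{jk}(\lambda_k-\lambda^+)^2=4\lambda+(\lambda+2-\lambda^+)^2=(2-\lambda^+)^2+\lambda(8+\lambda-2\lambda^+).
$$
Since $8+\lambda-2\lambda^+=8-3s-s^2$, this is \eqref{SmallMean}.
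\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
When $n=3$, fact (b) gives $|\Sigma|\geq2\pi^2>\frac{14\pi}{3}$. So suppose $n\geq4$ and let $m$ be the multiplicity of the eigenvalue $2$. The coordinate functions are linearly independent on $\Sigma$, so $m\geq n+1\geq5$.

Divide the positive integers into the three sets
$$
I=\{j:\lambda_j=2\},\qquad J=\{j:0<\lambda_j<\tfrac34\},\qquad K=\{j:\lambda_j\geq\tfrac34,\ \lambda_j\neq2\},
$$
where $J$ may be empty. For sets of indices $P$ and $Q$ write
$$
S(P,Q)=\sum_{j\in P}\sum_{k\in Q}w_{jk}E(\lambda_j,\lambda_k).
$$
As $S(K,K)\geq0$, Proposition \ref{FormulaProp} gives
\begin{equation}\label{Split}
\frac{|\Sigma|}{\pi}-4\geq\big(S(I,I)+2S(I,K)+2S(I,J)\big)+\big(S(J,J)+2S(J,K)\big).
\end{equation}
For $j\in J$ let $W_j=\sum_{k\in I}w_{jk}$, so $0\leq W_j\leq1$. By Lemma \ref{QuadraticLem},
$$
S(I,I)+2S(I,K)+2S(I,J)\geq\sum_{j\in I}\sum_{k\geq1}w_{jk}\,q(\lambda_k)-\sum_{j\in J}W_j\,r(\lambda_j).
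$$
By symmetry, $S(J,J)$ does not change if each of its terms is multiplied by $\frac{2\lambda_k}{\lambda_j+\lambda_k}$. This factor is also at most $2$. Hence, by Lemma \ref{SmallLem},
\begin{align*}
S(J,J)+2S(J,K)&\geq\sum_{j\in J}\sum_{k\in J\cup K}w_{jk}\,p_{\lambda_j}(\lambda_k)\\
&=\sum_{j\in J}\big((1-W_j)\,p_{\lambda_j}(2)+r(\lambda_j)\big)\geq\sum_{j\in J}W_j\,r(\lambda_j).
\end{align*}
Substituting these two estimates into \eqref{Split} yields
\begin{equation}\label{Reduced}
\frac{|\Sigma|}{\pi}-4\geq\sum_{j\in I}\sum_{k\geq1}w_{jk}\,q(\lambda_k).
\end{equation}

The right hand side is determined by $m$. Indeed, $\sum_{j\in I}w_{j0}=1$, so \eqref{SumRules} gives
\begin{equation}\label{Moments}
\sum_{j\in I}\sum_{k\geq1}w_{jk}=m-1,\quad\sum_{j\in I}\sum_{k\geq1}w_{jk}\lambda_k=4m,\quad\sum_{j\in I}\sum_{k\geq1}w_{jk}\lambda_k^2=24m.
\end{equation}
The corresponding sums of $(\lambda_k-6)^2$ and $(\lambda_k-\frac{20}{3})^2$ are therefore $12m-36$ and $\frac19(136m-400)$. Thus
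$$
\frac{|\Sigma|}{\pi}\geq4+\frac{12m-36}{8}-\frac{4(136m-400)}{675}=\frac23(m+3)+\frac{37m-175}{1350}.
$$
The last fraction is positive because $m\geq5$. Hence $|\Sigma|>\frac{2\pi}{3}(m+3)\geq\frac{2\pi}{3}(n+4)$.
\end{proof}

\begin{rem}\label{VeroneseRem}
On $\Sigma_{\mathbb{RP}}$ the sum in \eqref{Formula} equals $2$. A product of two coordinate functions involves only the eigenvalues $0$, $2$ and $\frac{20}{3}$. By \eqref{Moments}, the rows in $I$ give the last two of these the total weights $\frac{10}{7}$ and $\frac{18}{7}$. The terms we have kept then add up to $\frac{10}{7}E(2,2)+\frac{36}{7}E(2,\frac{20}{3})\approx1.35$, whereas the right hand side of \eqref{Reduced} is about $1.34$. So almost all of the loss comes from discarding $S(K,K)$, and reaching $6\pi$ in $\mathbb{S}^4$ by this method would require a lower bound for that term.
\end{rem}

\section{Surfaces of small area and points of low density}
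We now deduce the two corollaries.
\begin{proof}[Proof of Corollary \ref{AreaCor}]
By fact (a), $\Sigma$ is embedded. Let $\mathbb{S}^l$ be the smallest totally geodesic sphere containing it. Theorem \ref{MainThm} rules out $l\geq5$, and fact (b) rules out $l=3$, since $2\pi^2>6\pi$. If $l=2$ we are in Case (1). If $l=4$, then $|\Sigma|>16\pi/3$ by Theorem \ref{MainThm}, and we are in Case (3) unless the normal Euler number is non-zero.

If it is non-zero, then fact (d) gives $\Sigma=\psi(\Sigma_{\mathbb{RP}})$ for a conformal transformation $\psi$ of $\mathbb{S}^4$. The conformal factor of $\psi$ is a constant multiple of $(1+v\cdot\mathbf{x})^{-1}$ for some $v\in\Real^5$. As $\Sigma_{\mathbb{RP}}$ and its image are both minimal, the transformation law for the mean curvature forces the normal part of $v$ to vanish along $\Sigma_{\mathbb{RP}}$. The cone over $\Sigma_{\mathbb{RP}}$ has an isolated singularity, so it is not invariant under any translation, and hence $v=0$. That is, $\psi$ is an isometry and we are in Case (2).

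Finally, suppose the Morse index of $\Sigma$ in $\mathbb{S}^n$ is at most $n+1$. The stability operator splits into that of $\Sigma\subset\mathbb{S}^4$ and $n-4$ copies of $\Delta_\Sigma+2$. Each copy contributes at least one to the index. So $\Sigma$ has index at most five in $\mathbb{S}^4$, and fact (c) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AllardCor}]
Let $C$ be a tangent cone of $V$ at the point in question. By the monotonicity formula, every density of $C$, and of its iterated tangent cones, is at most $4/3$. A tangent cone to $C$ at a point other than the origin has the form $C'\times\Real$, where $C'$ is a two-dimensional stationary integral cone. Likewise, a tangent cone to $C'$ away from the origin has the form $C''\times\Real$, where $C''$ is a stationary union of rays with integer multiplicities.

As the density of $C''$ is less than $3/2$, it is a line of multiplicity one. By Allard's theorem \cite{Allard}, $C'$ is smooth away from the origin. Its link is then a union of great circles, and the density bound makes $C'$ a plane of multiplicity one. By Allard's theorem again, the link of $C$ is a closed embedded minimal surface, $\Sigma$, of multiplicity one, and $|\Sigma|\leq16\pi/3$.

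Each component of $\Sigma$ has area at least $4\pi$, so $\Sigma$ is connected. After increasing $N$ if necessary, Corollary \ref{AreaCor} shows that $\Sigma$ is a totally geodesic sphere. Hence $V$ has density one at the point, and a last application of Allard's theorem shows that it is smooth nearby.
\end{proof}

\end{document}
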